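\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,times,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\PHI{\boldsymbol\Phi}
\newcommand\pr{\mathbb P}
\newcommand\Erw{\mathbb E}
\newcommand\eps{\varepsilon}
\newcommand\eul{\mathrm e}
\newcommand\suc{\mathrm{success}}
\newcommand\Bin{\mathrm{Bin}}
\newcommand\Po{\mathrm{Po}}
\newcommand\Li{\mathrm{Li}_2}
\newcommand\cF{\mathcal F}
\newcommand\cR{\mathcal R}
\newcommand\cT{\mathcal T}
\newcommand\cV{\mathcal V}
\newcommand\walksat{\textnormal{\texttt{Walksat}}}

\begin{document}
\title{Walksat stalls at density $2^k/k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We locate the threshold of the \walksat\ algorithm on random $k$-SAT formulas for large $k$. Write the clause/variable density as $m/n=r2^k/k$. If $r\le1-\eps$, then with high probability \walksat\ finds a satisfying assignment within $O(n/k)$ steps. If $r\ge1+\eps$, then with high probability it needs exponentially many steps. This confirms a prediction of Semerjian and Monasson. Previously, success was known for $r\le1/25$ and failure for $r\ge c\ln^2k$. We also determine the exponent: from $r=1+\eps$ almost up to the satisfiability threshold, a run of any length between $n$ and $\eul^{o(n)}$ succeeds with probability $\exp(-(1+o_k(1))\zeta(r)n/k)$, where $\zeta$ is the Legendre transform of the dilogarithm.
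\end{abstract}
\maketitle

\section{Introduction and results}

\subsection{Background and motivation}
Let $\PHI=\PHI_k(n,m)$ be a $k$-CNF on a set $V$ of $n$ variables whose $km$ literals are independent and uniformly distributed. An event holds \emph{with high probability} (w.h.p.) if its probability tends to one as $n\to\infty$ with $k$ fixed.

The algorithm \walksat\ \cite{Pap,Sch} starts at a uniformly random assignment. In each step it selects a violated clause uniformly at random, picks one of its $k$ positions uniformly at random, and flips the variable in that position. It halts as soon as no clause is violated. For a formula $\Phi$ let $\suc(\Phi,\omega)$ be the probability, over the choices of the algorithm, that it halts after at most $\omega$ steps.

For large $k$ the formula $\PHI$ is satisfiable w.h.p.\ up to density $m/n\approx2^k\ln2$ \cite{AP}, and its set of satisfying assignments shatters at about $2^k\ln k/k$ \cite{AC}. Non-rigorous calculations of Semerjian and Monasson \cite{SM} predict that \walksat\ passes from linear to exponential running time earlier, at $(1+o_k(1))2^k/k$. Coja-Oghlan and Frieze \cite{CF} proved linear running time for $m/n\le2^k/(25k)$. Coja-Oghlan, Haqshenas and Hetterich \cite{CHH} proved that w.h.p.
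$$\suc(\PHI,\lceil\exp(n/k^2)\rceil)\le\exp(-n/k^2)\qquad\text{if }m/n\ge c2^k\ln^2k/k,$$
where $c$ is a constant. We close the gap from both sides.

\subsection{The main results}
Let
$$r=\frac{k}{2^k}\cdot\frac mn,\qquad \Li(\varphi)=\sum_{j\ge1}\frac{\varphi^j}{j^2},\qquad \zeta(r)=\max_{0\le\varphi\le1}\big(r\varphi-\Li(\varphi)\big).$$
Then $\zeta(r)>0$ exactly if $r>1$. Moreover, $\zeta(r)\sim(r-1)^2$ as $r\downarrow1$, and $r-\pi^2/6\le\zeta(r)\le r$.

\begin{theorem}\label{thm_fail}
For every $\eps>0$ there is $k_0$ such that for all $k\ge k_0$ and all $m/n\ge(1+\eps)2^k/k$, w.h.p.
\begin{equation}\label{eq_main}
\suc(\PHI,\omega)\le\omega\exp\big(-(1-\eps)\zeta(r)n/k\big)\qquad\text{for all }\omega\ge1.
\end{equation}
\end{theorem}

Compared with \cite{CHH}, the density drops by a factor of order $\ln^2k$, and the exponent grows from $n/k^2$ to order $rn/k$. The next two theorems show that both the density and the exponent are asymptotically optimal.

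\begin{theorem}\label{thm_succeed}
For every $\eps>0$ there is $k_0$ such that for all $k\ge k_0$ and all $m/n\le(1-\eps)2^k/k$, w.h.p.
$$\suc(\PHI,\lceil2n/(\eps k)\rceil)\ge1-\exp(-\Omega(n)).$$
\end{theorem}

\begin{theorem}\label{thm_sharp}
For every $\eps>0$ there is $k_0$ such that for all $k\ge k_0$ and $(1+\eps)2^k/k\le m/n\le2^k\ln2-k$, w.h.p.
$$\suc(\PHI,n)\ge\exp\big(-(1+\eps)\zeta(r)n/k\big).$$
\end{theorem}

Thus, in the range of Theorem~\ref{thm_sharp}, \walksat\ restarted after every $n$ steps needs $\exp((1+o_k(1))\zeta(r)n/k)$ steps, and no other restart schedule has a smaller exponent. For a single run without restarts we prove this estimate only as a lower bound on the running time. All three theorems concern large $k$, and we do not estimate $k_0$.

\subsection{Related work}
Semerjian and Monasson \cite{SM}, and also Barthel, Hartmann and Weigt \cite{BHW}, studied \walksat\ through Markovian approximations. Both papers explain the exponential running time as the wait for a large fluctuation in the number of violated clauses. Our results justify this picture for large $k$.

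On the rigorous side, Alekhnovich and Ben-Sasson \cite{AB} proved linear running time on random $3$-CNFs of density below $1.63$, and Berenbrink et al.\ \cite{BCC} proved it throughout the satisfiable phase of random $2$-SAT. For large $k$ the best previous bounds that we know of are those of \cite{CF,CHH}. Bresler and Huang \cite{BH} showed that low degree polynomials and local algorithms fail above density about $4.911\cdot2^k\ln k/k$. A bound for such a broad class cannot reach $2^k/k$, because the class includes the algorithm \texttt{Fix} \cite{Fix}, which succeeds up to $(1-o_k(1))2^k\ln k/k$.

We use several ideas from earlier work. The division into a statement about quasirandom formulas and a statement about $\PHI$ follows \cite{CHH}. Taking a first moment over many distant assignments goes back to Rahman and Vir\'ag \cite{RV} and Gamarnik and Sudan \cite{GS}, and it underlies the mists of \cite{CHH}. Here the assignments are the endpoints of independent runs of the algorithm, and they are weighted by their probabilities instead of being counted. The closure and matching construction in Section~\ref{sec_stale} is adapted from \cite{CF}. A variant of \walksat\ in which each violated clause acts at a constant rate appears in \cite{SM}.

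\subsection{Notation and preliminaries}
We put $N=n/k$ and assume that $0<\eps<1$. The constant $k$ is large in terms of $\eps$, and $n$ is large in terms of $k$. All estimates are uniform in $r$ in the stated ranges.

Let $U(\sigma)$ be the number of clauses violated by an assignment $\sigma$, and let $S(\Phi)$ be the set of satisfying assignments. Let $\Delta(\sigma,\tau)$ be the set of variables on which $\sigma$ and $\tau$ differ. For $v\in V^k$ let $C_\sigma(v)$ be the unique clause with variable sequence $v$ that $\sigma$ violates. Then $\tau$ violates $C_\sigma(v)$ if and only if $v$ avoids $\Delta(\sigma,\tau)$.

In the \emph{Poisson formula} $\PHI'$, each of the $(2n)^k$ possible clauses has $\Po(\lambda)$ copies independently, where $\lambda=m/(2n)^k$. Thus $\lambda n^k=rN$ and $\lambda kn^{k-1}=r$. Conditioned on having $m$ clauses, $\PHI'$ is distributed as $\PHI$. Hence, if $r\le k$ and $F\ge0$ does not depend on the order of the clauses, then
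\begin{equation}\label{eq_poisson}
\Erw F(\PHI)\le O(\sqrt n)\,\Erw F(\PHI').
\end{equation}
We will use the Chernoff bound in the form
\begin{equation}\label{eq_bin}
\pr[\Bin(t,p)\ge z]\le(\eul tp/z)^z\qquad(z>0).
\end{equation}
A Hamming ball of radius $\beta n\le n/2$ has at most $\eul^{H(\beta)n}$ elements, where $H(\beta)=-\beta\ln\beta-(1-\beta)\ln(1-\beta)$.

Finally, the function $\chi(u)=\Li'(u)=-\ln(1-u)/u$ increases from $1$ to $\infty$ on $(0,1)$. For $r>1$ the maximum defining $\zeta(r)$ is attained at the point $\theta=\theta(r)$ with $\chi(\theta)=r$, so
\begin{equation}\label{eq_zeta}
\zeta(r)=\int_0^\theta(r-\chi(u))\,du.
\end{equation}
As $\zeta(r)/r$ is non-decreasing, we have $\zeta(r)\ge c_\eps r$ for all $r\ge1+\eps$, where $c_\eps=\zeta(1+\eps)/(1+\eps)>0$.

\section{Outline}

The following heuristic explains the threshold. Suppose that $yN$ clauses are violated and that \walksat\ flips a variable whose surroundings are still random. The flip repairs about $1+\Po(y)$ clauses and breaks about $\Po(r)$. So the number of violated clauses has drift $r-1-y$. For $r<1$ it should reach zero after $O(N)$ steps, and for $r>1$ it should stay near $(r-1)N$.

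There are two obstacles to a proof. The first is that the algorithm may flip a variable repeatedly. We control this with one expansion property. For $0<\gamma<1/10$ let $\delta_\gamma=32^{-1/\gamma}$, and call $\Phi$ \emph{$\gamma$-quasirandom} if the following holds.
\begin{description}
\item[Q] Every set $Z$ of at most $\delta_\gamma n/k$ clauses of $\Phi$ contains at least $(1-\gamma)k|Z|$ distinct variables.
\end{description}

\begin{proposition}\label{prop_quasi}
If $k$ is large in terms of $\gamma$ and $m\le2^kn$, then $\PHI$ is $\gamma$-quasirandom w.h.p.
\end{proposition}

For $D\subset V$, call a step \emph{$D$-stale} if it flips a variable that lies in $D$ or was flipped in an earlier step.

\begin{proposition}\label{prop_stale}
Let $\Phi$ be $\gamma$-quasirandom, let $k\ge1/\gamma$, and suppose that $|D|+t\le\gamma\delta_\gamma n/2$. From any starting assignment, the number of $D$-stale steps among the first $t$ steps of \walksat\ is stochastically dominated by
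$$2\,\Bin(t,4\gamma)+\frac{|D|+t}{\gamma k}.$$
\end{proposition}

Steps that are not performed because the algorithm has halted are not counted. Both propositions are proved in Section~\ref{sec_stale}. Theorem~\ref{thm_succeed} follows from them by a short count in Section~\ref{sec_succeed}.

The second obstacle is that a run of exponential length exposes the entire formula. By the Markov property, it suffices to bound the probability $p(\sigma)$ of halting after exactly $T$ steps from $\sigma$, for one suitable $T$ and for \emph{every} $\sigma$. But the bound we seek is about $\eul^{-\zeta(r)N}$, which is too weak for a union bound over $2^n$ assignments.

We therefore start $\ell=k^2$ independent runs at $\sigma$. By Proposition~\ref{prop_stale} they move apart, so that they end in nearly disjoint parts of the formula. On this event, the probability that all of them halt at time $T$, averaged over the formula, is at most about $\eul^{-\ell\zeta(r)N}$. Now the union bound is affordable. This gives the following statement, proved in Section~\ref{sec_low}.

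\begin{proposition}\label{prop_low}
For every $\eps>0$ there is $\delta>0$ such that \eqref{eq_main} holds w.h.p.\ if $k$ is large and $1+\eps\le r\le\delta k$.
\end{proposition}

When $r$ is of order $k$, \walksat\ is close to simple random walk on the hypercube. We use this in Section~\ref{sec_high}.

\begin{proposition}\label{prop_high}
For all $\eps,\delta>0$, \eqref{eq_main} holds w.h.p.\ if $k$ is large and $\delta k\le r\le k$.
\end{proposition}

If $r>k$, then $\Erw|S(\PHI)|\le2^n\eul^{-rN}\le(2/\eul)^n$, so $\PHI$ is unsatisfiable w.h.p. Hence Propositions~\ref{prop_low} and~\ref{prop_high} imply Theorem~\ref{thm_fail}. Finally, in Section~\ref{sec_sharp} we prove Theorem~\ref{thm_sharp} by tracing trajectories backwards from satisfying assignments.

\section{Proof of Propositions~\ref{prop_quasi} and~\ref{prop_stale}}\label{sec_stale}

\begin{proof}[Proof of Proposition~\ref{prop_quasi}]
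Fix $z$ clauses, where $x=kz/n\le\delta_\gamma$, and reveal their $kz$ variables in order. Each one repeats an earlier one with conditional probability at most $x$. If the set violates \textbf{Q}, there are more than $\gamma kz$ repetitions. Hence the expected number of violating sets of size $z$ is at most
$$\binom mz2^{kz}x^{\gamma kz}\le\big(\eul k4^kx^{\gamma k-1}\big)^z\le\big(\eul k4^k\delta_\gamma^{\gamma k-2}x\big)^z\le x^z,$$
because $\delta_\gamma^{\gamma k}=32^{-k}$ and $k$ is large. The sum of $(kz/n)^z$ over $1\le z\le\delta_\gamma n/k$ is $o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_stale}]
We maintain a set $K$ of variables and a set $Z$ of clauses, starting from $K=D$ and $Z=\emptyset$. After each step we add the flipped variable to $K$. Before the first step and after each step we \emph{close} the pair: while some clause outside $Z$ has at least $2\gamma k$ positions occupied by variables of $K$, we add it to $Z$ and add its variables to $K$.

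At all times $K$ contains the variables of $Z$, and $|K|\le|D|+t+(1-2\gamma)k|Z|$. So as long as $|Z|\le\delta_\gamma n/k$, property \textbf{Q} gives
\begin{equation}\label{eq_Z}
|Z|\le\frac{|D|+t}{\gamma k}\le\frac{\delta_\gamma n}{2k}.
\end{equation}
Since $Z$ grows by one clause at a time, \eqref{eq_Z} holds throughout.

Next we give each $C\in Z$ a set $P(C)$ of its own variables. Let $Z'$ be the set of clauses added in one closing. Let $K^\circ$ be the set $K$ at the end of the previous closing, or $K^\circ=\emptyset$ if there was none. By \textbf{Q} and Hall's theorem, we can choose $\lfloor(1-\gamma)k\rfloor$ variables from each $C\in Z'$ so that these sets are disjoint. Obtain $P(C)$ by deleting the variables in $K^\circ$. Fewer than $2\gamma k$ are deleted, since $C$ was not added earlier. Hence $|P(C)|\ge(1-4\gamma)k$. All previously chosen sets lie in $K^\circ$, so the sets $P(C)$, $C\in Z$, are pairwise disjoint.

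Call a step \emph{erratic} if it selects a clause outside $Z$ and flips a variable in $K$, or if it selects a clause $C\in Z$ and flips a variable outside $P(C)$. Given the past, a step is erratic with probability at most $4\gamma$. So the number $X$ of erratic steps is dominated by $\Bin(t,4\gamma)$.

Let $\Gamma$ be the number of $C\in Z$ in which all literals on the variables of $P(C)$ are false. Adding a clause to $Z$ increases $\Gamma$ by at most one, and so does an erratic step. A non-erratic step decreases $\Gamma$ by one if it selects a clause in $Z$, and leaves $\Gamma$ unchanged otherwise. Since $\Gamma$ starts at zero and is non-negative, at most $|Z|+X$ non-erratic steps select a clause in $Z$. Every $D$-stale step flips a variable in $K$, so it is erratic or selects a clause in $Z$. Hence there are at most $2X+|Z|$ such steps, and the assertion follows from \eqref{eq_Z}.
\end{proof}

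\section{Proof of Theorem~\ref{thm_succeed}}\label{sec_succeed}

Let $t=\lceil2N/\eps\rceil$ and $\gamma=\eps/30$. Let $J$ be the number of clauses, counted with multiplicity, that are violated at some point before step $t$ is performed. Let $B$ be the number of $\emptyset$-stale steps among the first $t$ steps. We claim that
\begin{equation}\label{eq_count}
\text{if \walksat\ performs $t$ steps, then }t\le J+B.
\end{equation}
At most $J$ of these steps select a copy of a clause for the first time. Suppose that step $s$ selects a copy that was last selected in step $s'<s$, and let $x$ be the variable flipped in step $s'$. That flip made a literal of the clause true, so $x$ is flipped again before step $s$. Map $s$ to the first flip of $x$ after $s'$, which is a stale step. The image determines $s'$ and hence $s$, so the map is injective. This proves \eqref{eq_count}.

Run the algorithm on $\PHI'$, and reveal the multiplicity of a clause when it is violated for the first time. The next step depends only on what has been revealed. Initially $n^k$ multiplicities are revealed. Each step reveals at most $kn^{k-1}$ more, because a newly violated clause contains the flipped variable. Thus $J$ is dominated by a Poisson variable with mean
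$$r(N+t)\le(1-\eps)t+N\le(1-\eps/2)t.$$
So $J>(1-\eps/3)t$ has probability $\eul^{-\Omega(n)}$. By \eqref{eq_poisson} and Markov's inequality, w.h.p.\ the same holds for the probability given $\PHI$.

Further, $\PHI$ is $\gamma$-quasirandom w.h.p. Since $8\gamma+1/(\gamma k)<\eps/3$ for large $k$, Proposition~\ref{prop_stale} then shows that $B<\eps t/3$ with probability $1-\eul^{-\Omega(n)}$. Hence $J+B<t$ with probability $1-\eul^{-\Omega(n)}$, and in that case the algorithm halts before step $t$ by \eqref{eq_count}. \qed

\section{Proof of Proposition~\ref{prop_low}}\label{sec_low}

Write $\zeta=\zeta(r)$ and $\eta=\eps/4$. Choose $A\ge12$ and $0<\beta<1$ such that
\begin{equation}\label{eq_const}
\eul^{-A/2}+2\beta\ln(1/\eta)\le\eta c_\eps/2.
\end{equation}
Choose $\gamma$ small in terms of $A$ and $\beta$, and let $\delta=\gamma\delta_\gamma/(20A)$. Put
$$t_0=\lceil A(r+\ln k)N\rceil,\qquad t_1=\lceil ArN\rceil,\qquad T=t_0+t_1,\qquad d=\lfloor\beta rN\rfloor,\qquad\ell=k^2.$$
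For $r\le\delta k$ and large $k$ we have $2T\le\gamma\delta_\gamma n/2$.

Consider a run $\cR$ of $t\le T$ steps. Its \emph{tail} consists of its last $\min\{t,t_1\}$ steps. The run is \emph{regular} if at most $d$ steps of the tail flip a variable that was flipped earlier in $\cR$. A step is \emph{single} if no other step of $\cR$ flips the same variable. A step that is not single either repeats a flip, or is the first flip of a variable that is flipped again later. Therefore,
\begin{equation}\label{eq_single}
\text{the tail of a regular run contains at most $2d$ steps that are not single.}
\end{equation}
For two runs $\cR,\cR'$ of $T$ steps, let $W(\cR,\cR')$ be the set of variables that are flipped by a single step among the first $t_0$ steps of $\cR$ and are never flipped in $\cR'$. We say that $\cR$ \emph{escapes} $\cR'$ if $|W(\cR,\cR')|\ge t_0/2$.

\begin{lemma}\label{lem_regular}
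Let $\Phi$ be $\gamma$-quasirandom, let $t\le T$, and let $\cR'$ be a fixed run of $T$ steps. From any starting assignment, each of the following events has probability at most $\eul^{-3rN}$.
\begin{enumerate}
\item \walksat\ performs $t$ steps, and they do not form a regular run.
\item \walksat\ performs $T$ steps, and the resulting run does not escape $\cR'$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), condition on the steps before the tail, and let $D$ be the set of variables that they flip. For large $k$ we have $T/(\gamma k)\le\beta rN/2$. By Proposition~\ref{prop_stale} and \eqref{eq_bin}, the probability is at most
$$\pr[\Bin(t_1,4\gamma)\ge\beta rN/4]\le(32\eul\gamma A/\beta)^{\beta rN/4}.$$
For (2), let $D$ be the set of variables flipped in $\cR'$. If the run $\cR$ has $B$ steps that are $D$-stale, then $|W(\cR,\cR')|\ge t_0-2B$. For large $k$ we have $2T/(\gamma k)\le t_0/8$. So the probability that $B>t_0/4$ is at most
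$$\pr[\Bin(2t_0,4\gamma)\ge t_0/16]\le(128\eul\gamma)^{t_0/16}.$$
Both bounds are at most $\eul^{-3rN}$ if $\gamma$ is small enough.
\end{proof}

Let $Y_t(\Phi,\sigma)$ be the probability that \walksat, started at $\sigma$, halts after exactly $t$ steps and that its run is regular. Let $Y^*(\Phi,\sigma)$ be the probability that $\ell$ independent runs from $\sigma$ all halt after exactly $T$ steps, that all are regular, and that each escapes every other one. The main estimate is the following.

\begin{lemma}\label{lem_annealed}
For every $\sigma$ and every $0\le t\le T$,
$$\Erw Y_t(\PHI',\sigma)\le\eul^{-(1-2\eta)\zeta N},\qquad\Erw Y^*(\PHI',\sigma)\le\eul^{-(1-2\eta)\zeta N\ell}.$$
\end{lemma}

We prove both bounds with one experiment on $\PHI'$. For the first bound we perform one run of $t$ steps from $\sigma$. For the second we perform $\ell$ runs of $t=T$ steps from $\sigma$, one after the other. Before each step we wait for an exponentially distributed time whose rate is the current number of violated clauses. This does not affect the law of the runs. If the rate is zero, the wait is infinite and the experiment is aborted.

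Number the steps of the whole experiment consecutively. Let $\cF_j$ record, for each of the first $j$ steps, the waiting time, the selected clause, whether and when this copy of the clause was selected before, and the chosen position. Let $L_j(C)$ be the total time spent during these steps at assignments that violate $C$. Define
$$E_j=\lambda\sum_C\big(\eul^{-L_{j-1}(C)}-\eul^{-L_j(C)}\big)\ge0,$$
where the sum is over all possible clauses. Set $E_j=0$ for the steps after an infinite wait.

\begin{lemma}\label{lem_exposure}
Suppose that $j$ steps have been performed. Given $\cF_j$, the numbers of copies of the clauses $C$ that have not been selected so far are independent $\Po(\lambda\eul^{-L_j(C)})$ variables. Moreover,
$$\Erw[\eul^{\varphi E_{j+1}}\mid\cF_j]\le(1-\varphi)^{-1}\qquad(0\le\varphi<1).$$
\end{lemma}
\begin{proof}
We use induction on $j$. Condition on $\cF_j$, let $\nu_C$ be the number of unselected copies of $C$, and let $\mathcal C$ be the set of possible clauses that the current assignment violates. We can think of every violated copy as ringing at rate one, with the first to ring being selected. As a function of $(\nu_C)$, the likelihood of waiting for time $h$ and then selecting a given previously selected copy is proportional to $\exp(-h\sum_{C\in\mathcal C}\nu_C)$. If instead a new copy of $C_0$ is selected, there is an extra factor $\nu_{C_0}$. Reweighting $\nu\sim\Po(\mu)$ by $\eul^{-h\nu}$ gives $\Po(\mu\eul^{-h})$. Reweighting a Poisson variable by its value and then subtracting one leaves its law unchanged. This proves the first assertion.

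Let $\Lambda=\lambda\sum_{C\in\mathcal C}\eul^{-L_j(C)}$ and let $h$ be the next waiting time. Then $E_{j+1}=\Lambda(1-\eul^{-h})$, and
$$\pr[h>s\mid\cF_j]\le\Erw\Big[\exp\Big(-s\sum_{C\in\mathcal C}\nu_C\Big)\,\Big|\,\cF_j\Big]=\exp(-\Lambda(1-\eul^{-s})).$$
Thus, given $\cF_j$, the variable $E_{j+1}$ is dominated by an exponential variable of mean one.
\end{proof}

Call the experiment \emph{good} if it is completed, all runs are regular, and each run escapes every other one. Fix a run $\cR$ of a good experiment. Denote its assignments by $\sigma=\sigma_0,\ldots,\sigma_t$. Re-index its waiting times and its variables $E_j$ as $h_1,\ldots,h_t$ and $E_1,\ldots,E_t$. Let $\cV$ be the set of all $v\in V^k$ that meet $W(\cR,\cR')$ for every other run $\cR'$; if there is only one run, then $\cV=V^k$. Let $L$ be the value of $L_j$ at the end of the experiment, and put
$$M(\cR)=\lambda\sum_{v\in\cV}\eul^{-L(C_{\sigma_t}(v))},\qquad w_j=\min\{1,\eul^{-(j-2d)/N}\}.$$
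The next lemma is deterministic.

\begin{lemma}\label{lem_mass}
In a good experiment, no clause $C_{\sigma_t}(v)$ with $v\in\cV$ is violated in any run other than $\cR$, and
$$M(\cR)\ge\big(1-3/k-\eul^{-A/2}\big)rN-\sum_{s=1}^tw_{t-s+1}E_s.$$
\end{lemma}
\begin{proof}
Since $A\ge12$, we have $\ell(1-t_0/(2n))^{k-1}\le1/k$. Hence, for every variable $x$,
\begin{equation}\label{eq_V}
\lambda|V^k\setminus\cV|\le rN/k,\qquad\lambda\,|\{v\in V^k\setminus\cV:x\text{ occurs in }v\}|\le r/k.
\end{equation}
Let $s_0=t-\min\{t,t_1\}$. For $s_0\le s\le t$, obtain $\rho_s$ from $\sigma_t$ by undoing the single steps among the steps $s+1,\ldots,t$. Thus $\rho_t=\sigma_t$. If there is another run $\cR'$, then $s_0=t_0$. In this case $\rho_s$ differs from $\sigma$ on all of $W(\cR,\cR')$, while every assignment of $\cR'$ agrees with $\sigma$ there. So for $v\in\cV$ the clause $C_{\rho_s}(v)$ is not violated in any other run. Taking $s=t$ gives the first assertion.

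For an assignment $\rho$ define
$$g(\rho,s,v)=1-\exp\Big(-\sum_{i=1}^sh_i\mathbf 1\{v\text{ avoids }\Delta(\rho,\sigma_{i-1})\}\Big),\qquad G(\rho,s)=\lambda\sum_{v\in\cV}g(\rho,s,v).$$
Then $M(\cR)=\lambda|\cV|-G(\rho_t,t)$. Let $s_0<s\le t$. The clauses $C_{\rho_{s-1}}(v)$ with $v\in\cV$ are violated only in $\cR$. So $G(\rho_{s-1},s)-G(\rho_{s-1},s-1)$ is a part of the sum that defines $E_s$, and
\begin{equation}\label{eq_wait}
G(\rho_{s-1},s)\le G(\rho_{s-1},s-1)+E_s.
\end{equation}
If step $s$ is not single, then $\rho_s=\rho_{s-1}$. We claim that if it is single, then
\begin{equation}\label{eq_flip}
G(\rho_s,s)\le\eul^{-1/N}G(\rho_{s-1},s)+r/k.
\end{equation}
Let $x$ be the flipped variable and write $g(v)=g(\rho_{s-1},s,v)$. The assignments $\sigma_0,\ldots,\sigma_{s-1}$ and $\rho_{s-1}$ all agree at $x$, and $\rho_s$ is $\rho_{s-1}$ with $x$ flipped. This has two consequences. First, $g(\rho_s,s,v)$ equals $0$ if $x$ occurs in $v$, and equals $g(v)$ otherwise. Second, replacing an entry of $v$ by $x$ does not decrease $g(v)$. By the second fact, excluding the value $x$ from one coordinate removes at least a $1/n$ fraction of the sum of $g$ over that coordinate. Applying this to the $k$ coordinates in turn gives
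$$\lambda\sum_{v\in V^k:\,x\text{ occurs in }v}g(v)\ge\big(1-(1-1/n)^k\big)\lambda\sum_{v\in V^k}g(v)\ge(1-\eul^{-1/N})G(\rho_{s-1},s).$$
By \eqref{eq_V}, the tuples outside $\cV$ contribute at most $r/k$ to the left side. Together with the first fact, this proves \eqref{eq_flip}.

Now iterate \eqref{eq_wait} and \eqref{eq_flip} over the tail. By \eqref{eq_single}, each $E_s$ is multiplied by at most $w_{t-s+1}$. The terms $r/k$ add up to at most $(r/k)\sum_{i\ge0}\eul^{-i/N}\le2rN/k$. The initial value $G(\rho_{s_0},s_0)$ is zero if $s_0=0$. Otherwise it is at most $rN$, and it is multiplied by at most $\eul^{-(t_1-2d)/N}\le\eul^{-A/2}$. Since $\lambda|\cV|\ge(1-1/k)rN$, the second assertion follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_annealed}]
Let $\ell'\in\{1,\ell\}$ be the number of runs, and let $\varphi=(1-\eta)\theta(r)$. Condition on the record $\cF_{\ell't}$ of a good experiment. By Lemma~\ref{lem_mass}, the sets of clauses that appear in $M(\cR)$ are disjoint for different runs. If all runs end in satisfying assignments, none of these clauses has an unselected copy. By Lemma~\ref{lem_exposure}, this has conditional probability
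$$\exp\Big(-\sum_\cR M(\cR)\Big)\le\exp\Big(-\varphi\sum_\cR M(\cR)\Big).$$
Insert the bound of Lemma~\ref{lem_mass}, drop the condition that the experiment is good, and apply the second part of Lemma~\ref{lem_exposure} one step at a time. The weights $w_j$ are deterministic, so the expectation in question is at most
\begin{equation}\label{eq_product}
\Big[\exp\big(-\varphi(1-3/k-\eul^{-A/2})rN\big)\prod_{j\ge1}(1-\varphi w_j)^{-1}\Big]^{\ell'}.
\end{equation}
Since $1-\varphi\ge\eta$, the logarithm of the product is at most
$$2d\ln(1/\eta)-N\int_0^\infty\ln(1-\varphi\eul^{-z})\,dz=2d\ln(1/\eta)+N\,\Li(\varphi).$$
By the convexity of $\Li$ we have $r\varphi-\Li(\varphi)\ge(1-\eta)\zeta$. So the logarithm of the bracket in \eqref{eq_product} is at most
$$-(1-\eta)\zeta N+\big(3/k+\eul^{-A/2}+2\beta\ln(1/\eta)\big)rN\le-(1-2\eta)\zeta N,$$
by \eqref{eq_const} and $\zeta\ge c_\eps r$.
\end{proof}

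\begin{proof}[Proof of Proposition~\ref{prop_low}]
By Proposition~\ref{prop_quasi}, Lemma~\ref{lem_annealed}, \eqref{eq_poisson} and Markov's inequality, w.h.p.\ $\PHI$ is $\gamma$-quasirandom and satisfies
$$2^{-n}\sum_\sigma\sum_{t\le T}Y_t(\PHI,\sigma)\le n^2\eul^{-(1-2\eta)\zeta N},\qquad\max_\sigma Y^*(\PHI,\sigma)\le3^n\eul^{-(1-2\eta)\zeta N\ell}.$$
Fix such a formula. The first inequality and Lemma~\ref{lem_regular} give $\suc(\PHI,T)\le\eul^{-(1-3\eta)\zeta N}$.

Let $p=p(\sigma)$ be the probability of halting after exactly $T$ steps from $\sigma$. Consider $\ell$ independent runs from $\sigma$. Apply Lemma~\ref{lem_regular} to one run while conditioning on the others. There are $\ell$ conditions of regularity and $\ell(\ell-1)$ conditions of escape, so
$$Y^*(\PHI,\sigma)\ge p^\ell-\ell^2p^{\ell-1}\eul^{-3rN}.$$
Hence either $p\le\eul^{-2rN}$, or $p^\ell\le2Y^*(\PHI,\sigma)$ and therefore $p\le\exp(2N/k-(1-2\eta)\zeta N)$. In both cases $p\le\eul^{-(1-3\eta)\zeta N}$ for large $k$.

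By the Markov property, the probability of halting after exactly $t>T$ steps is at most $\max_\sigma p(\sigma)$. Thus $\suc(\PHI,\omega)\le(\omega+1)\eul^{-(1-3\eta)\zeta N}$ for all $\omega\ge1$, which implies \eqref{eq_main}.
\end{proof}

\section{Proof of Proposition~\ref{prop_high}}\label{sec_high}

Here $\delta n\le rN\le n$. Choose $0<\eta<1$, $0<\beta<1/4$ and $A\ge1$ such that
$$\eta-\eta\ln\eta\le\eps/4,\qquad H(2\beta)+\eul^{-2A}\le\eps\delta/4.$$
Let $T=\lceil An\rceil$ and $\cT=\{\sigma:U(\sigma)\le\eta rN\}$. Each $U(\sigma)$ is binomial with mean $rN$. So by the Chernoff bound and Markov's inequality, w.h.p.
\begin{equation}\label{eq_T}
|\cT|\le n2^n\eul^{-(1-\eps/4)rN}.
\end{equation}

Given $U(\sigma)=u>0$, the $ku$ variables in the violated clauses are independent and uniform. By Hoeffding's inequality, the number of them that lie in a fixed set $D$ exceeds $ku|D|/n+\sqrt{kun}$ with probability at most $\eul^{-2n}$. There are only $4^n$ pairs $(\sigma,D)$. Hence w.h.p., for every $\sigma\notin\cT$, the law of the variable flipped from $\sigma$ is within total variation distance $(\eta r)^{-1/2}$ of the uniform law on $V$. Fix a formula with this property that satisfies \eqref{eq_T}.

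Let $(\xi_t)$ be the walk that flips a uniformly random variable in each step and has the same starting point as \walksat. Until \walksat\ enters $\cT$, we can couple the two so that in each step they flip different variables with conditional probability at most $(\eta\delta k)^{-1/2}$. By \eqref{eq_bin}, for large $k$ the probability that this happens more than $\beta n$ times in $T$ steps is at most $\eul^{-2n}$. Outside this event, if \walksat\ first enters $\cT$ at time $t\le T$, then $\xi_t$ is within distance $2\beta n$ of $\cT$.

If the starting point is uniform, then so is $\xi_t$. For an arbitrary starting point, the Fourier expansion on the hypercube gives
$$\max_\tau\pr[\xi_T=\tau]\le2^{-n}\sum_{j=0}^n\binom nj|1-2j/n|^T\le2^{1-n}(1+\eul^{-2T/n})^n\le2^{1-n}\exp(\eul^{-2A}n).$$
Therefore, both for a uniform start and $t\le T$, and for an arbitrary start and $t=T$, the probability that \walksat\ first enters $\cT$ at time $t$ is at most
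$$\eul^{-2n}+2^{1-n}|\cT|\exp\big((H(2\beta)+\eul^{-2A})n\big)\le\eul^{-2n}+2n\eul^{-(1-\eps/2)rN}\le\tfrac12\eul^{-(1-\eps)rN}.$$
By the Markov property, the same bound holds for a uniform start and every $t>T$. Since $S(\PHI)\subset\cT$ and $\zeta(r)\le r$, summing over $0\le t\le\omega$ gives \eqref{eq_main}. \qed

\section{Proof of Theorem~\ref{thm_sharp}}\label{sec_sharp}

Choose $R\ge2$ such that $r+1\le(1+\eps)(r-\pi^2/6)$ for all $r\ge R$. Choose $0<\eta<1$ with $(2R+2)\eta\le\eps\zeta(1+\eps)$, where $\zeta(1+\eps)$ is the value of $\zeta$ at $1+\eps$. We begin with a standard bound on the number of satisfying assignments.

\begin{lemma}\label{lem_solutions}
If $k$ is large and $m/n\le2^k\ln2-k$, then $|S(\PHI)|\ge2^n\eul^{-(r+\eta)N}$ w.h.p.
\end{lemma}
\begin{proof}
Achlioptas and Peres \cite{AP} proved that the random formula is satisfiable w.h.p.\ at densities below $2^k\ln2-(k+1)(\ln2)/2-1-o_k(1)$. In particular, this holds for $m'=\lfloor(2^k\ln2-k)n\rfloor$ clauses. Add $m'-m$ random clauses to $\PHI$. Given $\PHI$, the result is satisfiable with probability at most $|S(\PHI)|\exp(-2^{-k}(m'-m))$. Hence w.h.p.
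$$|S(\PHI)|\ge n^{-1}\exp(2^{-k}(m'-m))\ge2^n\exp(-rN-2k^22^{-k}N).\qedhere$$
\end{proof}

If $r\ge R$, then by Lemma~\ref{lem_solutions} the initial assignment is already satisfying with probability at least $\eul^{-(1+\eps)\zeta(r)N}$. From now on we assume that $1+\eps\le r\le R$. Write $\Po_y(a)=\eul^{-y}y^a/a!$.

\begin{lemma}\label{lem_psi}
There are constants $B,K,c>0$ depending only on $\eps$, and a function $\psi=\psi_r:[0,r]\to[-K,K]$ that is jointly continuous in $(r,y)$, such that
\begin{align}
\int_0^r\psi(y)\,dy&\ge r-\zeta(r)-2R\eta,\label{eq_int}\\
\sum_{a=0}^B\sum_{b=1}^B\big(\Po_y(a)\Po_r(b)-c\big)\,b\,\eul^{(a-b)\psi(y)}&\ge y+c\qquad(0\le y\le r).\label{eq_sub}
\end{align}
\end{lemma}
\begin{proof}
On $[0,\theta]$ the function $u\mapsto(1-u)(r-\chi(u))$ decreases strictly from $r-1$ to $0$. Let $u(y)$ be its inverse for $0\le y\le r-1$, and let $u(y)=0$ for $y>r-1$. Define
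$$\psi(y)=\min\Big\{\ln\frac1\eta,\ \ln\frac{r(1-u(y))}y\Big\}-\eta,$$
where the second entry is $+\infty$ at $y=0$. This function is jointly continuous on a compact set, and hence bounded.

We have $\int_0^r\ln(r/y)\,dy=r$. By Fubini's theorem and \eqref{eq_zeta},
$$-\int_0^r\ln(1-u(y))\,dy=\int_0^\theta\frac{(1-u)(r-\chi(u))}{1-u}\,du=\zeta(r).$$
Taking the minimum lowers the integral by at most $\int_0^{r\eta}\ln(r\eta/y)\,dy=r\eta$, and subtracting $\eta$ lowers it by $r\eta$. This proves \eqref{eq_int}.

With $z=\eul^{\psi(y)}$ we have
$$F(y):=\sum_{a\ge0,\,b\ge1}\Po_y(a)\Po_r(b)\,b\,z^{a-b}=\frac rz\exp\Big(\frac rz-r+yz-y\Big).$$
Clearly $F(0)>0$. For $y>0$ write $z=r(1-u)/y$. Then $u(y)<u<1$, and therefore
$$\ln\frac{F(y)}y=\frac u{1-u}\big(y-(1-u)(r-\chi(u))\big)>0.$$
So $F(y)>y$ on the compact set of admissible pairs $(r,y)$. By Dini's theorem, the strict inequality persists if we truncate the sum at a large integer $B$. By compactness, \eqref{eq_sub} then holds for small $c$.
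\end{proof}

A variable $x$ has \emph{type $(a,b)$} under $\rho$ if $\rho$ violates $a$ clauses containing $x$, and the assignment obtained from $\rho$ by flipping $x$ violates $b$ clauses containing $x$. Call $\rho$ \emph{atypical} if $y=U(\rho)/N<r$ and, for some $a,b\le B$, fewer than $(\Po_y(a)\Po_r(b)-c)n$ variables have type $(a,b)$.

\begin{lemma}\label{lem_typical}
There is $c'>0$, depending only on $\eps$, such that w.h.p.\ $\PHI$ has at most $2^n\eul^{-c'n}$ atypical assignments.
\end{lemma}
\begin{proof}
Fix $\rho$, work in $\PHI'$, and condition on $U(\rho)=yN<rN$. Let $(a(x),b(x))$ be the type of $x$. The numbers $a(x)$ are determined by the $yn$ variable occurrences in the violated clauses, which are independent and uniform. In particular, $a(x)\sim\Bin(yN,1-(1-1/n)^k)$. The number $b(x)$ counts the clauses that contain $x$ and whose true literals under $\rho$ are exactly those on $x$. These sets of clauses are disjoint for different $x$, and none of them is violated by $\rho$. So the $b(x)$ are independent $\Po(r+o(1))$ variables, and they are independent of the violated clauses.

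Thus the number of variables of type $(a,b)$ has mean $(\Po_y(a)\Po_r(b)+o(1))n$. It is a function of at most $(R+1)n$ independent variables, each of which can change it by at most two. By the bounded differences inequality, $\rho$ is atypical with probability at most $(B+1)^2\exp(-c^2n/(8R+8))$. The assertion follows from \eqref{eq_poisson} and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_sharp}]
Let $\kappa=1+c/(2R)$, choose $A\ge1$ with $\kappa^A\ge\eul^{(K+1)R}$, and let $T=\lceil AN\rceil\le n$. Fix a formula that satisfies the conclusions of Lemmas~\ref{lem_solutions} and~\ref{lem_typical}. For large $k$, the number of assignments within distance $T$ of an atypical one is at most
$$2^n\exp\big((H(2A/k)-c')n\big)\le|S(\PHI)|/2.$$
Let $\tau$ be a satisfying assignment that is not within distance $T$ of an atypical one.

Let $P(\rho',\rho)$ be the probability that a step of \walksat\ leads from $\rho'$ to $\rho$. Extend $\psi$ by $\psi(y)=\psi(r)$ for $y>r$, and put
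$$\Psi(\rho)=\exp\Big(N\int_0^{U(\rho)/N}\psi(y)\,dy\Big).$$
Call $\rho'$ a \emph{predecessor} of $\rho$ if it arises from $\rho$ by flipping a variable of some type $(a,b)$ with $a\le B$ and $1\le b\le B$. In this case $U(\rho')=U(\rho)-a+b\ge1$. With $y=U(\rho)/N$ we have, uniformly,
$$P(\rho',\rho)\ge\frac b{kU(\rho')}\ge\frac b{n(y+B/N)},\qquad\frac{\Psi(\rho)}{\Psi(\rho')}=(1+o(1))\eul^{(a-b)\psi(y)}.$$
So if $U(\rho)<rN$ and $\rho$ is not atypical, then \eqref{eq_sub} gives
\begin{equation}\label{eq_back}
\sum_{\rho'\text{ predecessor of }\rho}P(\rho',\rho)\frac{\Psi(\rho)}{\Psi(\rho')}\ge(1-o(1))\frac{y+c}{y+B/N}\ge\kappa.
\end{equation}

Consider all sequences $\tau=\rho_0,\rho_1,\ldots,\rho_j$ in which each term is a predecessor of the previous one, stopped at the first $j$ with $U(\rho_j)\ge rN$ or $j=T$. The \emph{weight} of a sequence is $\prod_{i=1}^jP(\rho_i,\rho_{i-1})$. We claim that
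\begin{equation}\label{eq_weights}
\sum_{\text{stopped sequences}}\frac{\text{weight}}{\kappa^j\,\Psi(\rho_j)}\ge1.
\end{equation}
Indeed, the sequence consisting of $\tau$ alone contributes one. By \eqref{eq_back}, replacing a sequence that has not yet stopped by all its one-step extensions does not decrease the sum.

Every stopped sequence satisfies
$$\kappa^j\,\Psi(\rho_j)\ge\exp\big((r-\zeta(r)-2R\eta)N-KB\big).$$
If $U(\rho_j)\ge rN$, this follows from \eqref{eq_int} and $U(\rho_j)\le rN+B$. Otherwise $j=T$, and the left side is at least $\kappa^{AN}\eul^{-KRN}\ge\eul^{RN}$. By \eqref{eq_weights}, the total weight of the stopped sequences is at least the same lower bound.

Read backwards, each stopped sequence is a complete trajectory of \walksat\ that halts at $\tau$ after at most $T$ steps. Its probability is $2^{-n}$ times its weight. Summing over the at least $|S(\PHI)|/2$ choices of $\tau$, we obtain
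$$\suc(\PHI,n)\ge\tfrac12\eul^{-(r+\eta)N}\exp\big((r-\zeta(r)-2R\eta)N-KB\big)\ge\eul^{-(\zeta(r)+(2R+2)\eta)N}\ge\eul^{-(1+\eps)\zeta(r)N}.\qedhere$$
\end{proof}

\end{document}
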